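# One frequency determines a buried obstacle together with the unknown medium around it

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimension $n\ge3$, the acoustic far-field pattern at one frequency determines an impenetrable Lipschitz obstacle, its mixed boundary condition, and the whole surrounding medium. The medium may have unknown Lipschitz interfaces with unknown transmission coefficients, and an arbitrary bounded measurable refractive index. The main step shows that a Green operator of $\Delta-q$, known on one open set, determines a bounded complex potential $q$ everywhere. This also solves the Calderón problem for bounded potentials with data on an arbitrary boundary patch.

## 1. Results

Throughout, $n\ge3$, $B_r=B(0,r)$ and $\mathbb S=\partial B_1$.

### 1.1 Statements

A *scatterer* $(D,\Gamma,\eta,m,\gamma)$ consists of the following data.

* The obstacle $D\subset\mathbb R^n$ is a bounded open Lipschitz set, possibly empty or disconnected. Its exterior $\Omega=\mathbb R^n\setminus\overline D$ is connected.
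* The sound-soft part $\Gamma$ is the closure of a relatively open subset of $\partial D$. The impedance $\eta\in L^\infty(\partial D\setminus\Gamma)$ satisfies $\operatorname{Re}\eta\ge0$.
* The refractive index $m\in L^\infty(\Omega;\mathbb C)$ satisfies $\operatorname{Im}m\ge0$ and equals $1$ outside a bounded set.
* The inverse density $\gamma>0$ satisfies $\gamma^{\pm1}\in L^\infty(\Omega)$, equals $1$ outside a bounded set, and is piecewise constant.

"Piecewise constant" means that $\gamma$ is locally constant on $\Omega\setminus\Sigma$ for a compact set $\Sigma\subset\overline\Omega$ of interfaces with the following property. There is a compact set $J\subset\Sigma$ of junctions, of zero $(n-1)$-dimensional Hausdorff measure, such that $\Sigma\cap\partial D\subset J$ and $\Sigma\setminus J$ is dense in $\Sigma$. Near each point of $\Sigma\setminus J$, the set $\Sigma$ is a Lipschitz graph with different values of $\gamma$ on its two sides. Thus interfaces may be nested, may meet each other, and may meet the obstacle.

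For $\kappa>0$ and $d\in\mathbb S$, the total field $u=e^{i\kappa x\cdot d}+u^s$ is the weak solution of
$$
\nabla\cdot\gamma\nabla u+\kappa^2\gamma m u=0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\Gamma,\qquad \gamma\partial_{\mathbf n}u+i\eta u=0\ \text{ on }\partial D\setminus\Gamma, \tag{1}
$$
with $u^s$ outgoing and $\mathbf n$ pointing into $\Omega$. Let $u^\infty(\hat x,d)$ be the far-field pattern of $u^s$.

**Theorem A.** *Fix $\kappa>0$. If the far-field patterns of two scatterers agree on a nonempty open subset of $\mathbb S\times\mathbb S$, then $D_1=D_2$, $\Gamma_1=\Gamma_2$, and, almost everywhere, $\eta_1=\eta_2$, $m_1=m_2$ and $\gamma_1=\gamma_2$.*

Some restriction on $\gamma$ is necessary. If $D=\emptyset$ and $\gamma$ is smooth, the substitution $u\mapsto\sqrt\gamma\,u$ shows that $(m,\gamma)$ and $(m-\kappa^{-2}\Delta\sqrt\gamma/\sqrt\gamma,\,1)$ have the same far field.

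Let $O\subset\mathbb R^n$ be open, let $q\in L^\infty_{\rm loc}(O;\mathbb C)$, and put $L=\Delta-q$. A *Green operator* for $L$ is a continuous linear map $G:L^2_c(O)\to L^2_{\rm loc}(O)$ such that
$$
LGg=g\quad(g\in L^2_c(O)),\qquad GL\varphi=\varphi\quad(\varphi\in C_c^\infty(O)).
$$
The subscript $c$ means compact support. No boundary condition is specified. Two operators *agree on* an open set $U$ if $G_1g=G_2g$ on $U$ for all $g\in L^2_c(U)$.

**Theorem B.** *Let $O$ be connected and let $q_1,q_2\in L^\infty_{\rm loc}(O;\mathbb C)$. If Green operators for $\Delta-q_1$ and $\Delta-q_2$ agree on some nonempty open subset of $O$, then $q_1=q_2$ in $O$.*

**Corollary C.** *Let $M$ be a bounded connected Lipschitz domain, and let $\Gamma_0\subset\partial M$ be nonempty and relatively open. Let $q_1,q_2\in L^\infty(M;\mathbb C)$, and assume that $0$ is a Dirichlet eigenvalue for neither potential. If the Dirichlet-to-Neumann maps agree on $\Gamma_0$ for all Dirichlet data supported in $\Gamma_0$, then $q_1=q_2$.*

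### 1.2 Earlier work and what is new

Liu and Zhang [15] treat $n=3$, with a $C^2$ obstacle inside a homogeneous layer bounded by a $C^2$ interface. They determine the interface, the obstacle and its boundary condition, provided the wave number $k_1$ of the layer and its transmission coefficient $\lambda_0\ne1$ are known. This is the case $\gamma=\lambda_0$, $m=k_1^2/\kappa^2$ in the layer. The strongest related scattering results I know are the following.

* Elschner and Hu [4] determine an obstacle and an unknown *piecewise homogeneous* medium in the plane.
* Yang, Zhang and Zhang [21] allow a bounded variable index, a buried obstacle and $\lambda_0=1$. They determine the *outer boundary* of the medium, but not its contents.
* H. Liu and X. Liu [14] determine an obstacle and a medium from an admissible class, using an *interval of frequencies*.
* *Without an impenetrable obstacle*, a variable index is determined at one frequency [16, 17, 20], also behind a transmission interface [8].

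The local data problem of Corollary C was solved in the plane, for smoother potentials, in [6]. For $n\ge3$ there are results under geometric restrictions [10, 11], and results for the linearized problem [1, 3]. The preprint [22] gives recovery near a strictly convex boundary under smoothness and support assumptions. In October 2026, Busch, Liimatainen and Uhlmann [1] describe the local problem for potentials as open in general, even in Euclidean space.

The paper [1] also reports announced solutions of the *smooth* anisotropic Calderón problem, based on unique continuation. The preprint [23] states uniqueness for *smooth real* potentials on a known smooth manifold. I know these works only from summaries. They may yield smooth cases of the results above, and I claim no priority for the general strategy of continuing Green kernels. No result from them is used here.

To my knowledge, Theorem A is the first fixed-frequency result for $n\ge3$ that recovers an unknown obstacle together with an arbitrary unknown bounded index. Theorem B and Corollary C are likewise new for bounded measurable potentials. The case $n=2$ is not treated.

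### 1.3 Method

Agreement of Green operators gives a map $T$ that transfers local solutions of one equation to the other (§6). We apply $T-I$ to solutions vanishing to order $k$ at a moving point $x$, and evaluate the result at $x$. If these solutions are also normalized at infinity (§4), the resulting functions $a_k(x)$ satisfy an exact system coupling only $a_k$ and $a_{k-1}$. Its coefficients are controlled by the $L^\infty$ norms of the potentials. A Carleman inequality for this system (§3) forces $a_0=0$, and hence $q_1=q_2$ (§5).

Several ingredients are borrowed. Lemma 1 is the classical Carleman inequality with half-integer weights; compare [9]. Identity (8) is of Guillemin–Kazhdan type [5], and weights depending on the spherical harmonic degree appear in [18]. Quantitative Runge approximation by duality follows [19]. The use of a touching ball and an inversion follows [3]. Probing interfaces with concentrated sources goes back to [7, 12].

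## 2. Propagation of smallness

Put $\|v\|_{(\beta)}^2=\int_{\mathbb R^n}|v|^2|y|^{-2\beta-n}\,dy$.

**Lemma 1.** *Let $k\ge0$ be an integer and $\beta=k-\frac12$. If $v\in H^2_{\rm loc}(\mathbb R^n\setminus\{0\})$ and $\|v\|_{(\beta)}<\infty$, then*
$$
\|v\|_{(\beta)}\le\frac4{k+1}\|\Delta v\|_{(\beta-2)}.
$$

*Proof.* Write $v(e^t\omega)=e^{\beta t}w(t,\omega)$, so that $w\in L^2(\mathbb R\times\mathbb S)$. On spherical harmonics of degree $\ell$, the map $w\mapsto e^{(2-\beta)t}\Delta v$ is
$$
(\partial_t+\beta-\ell)(\partial_t+\beta+\ell+n-2).
$$
Its Fourier symbol has modulus at least $\frac12\cdot\frac{k+1}2$. Apply Plancherel's theorem. ∎

**Lemma 2.** *Let $q$ be bounded and $\Delta v=qv$. The following hold with $C$ independent of $v$.*

*(a) For concentric balls of radii $r_1<r_2<r_3$ and $0<\theta<\log(r_3/r_2)/\log(r_3/r_1)$,*
$$
\|v\|_{L^2(B_{r_2})}\le C\|v\|_{L^2(B_{r_1})}^\theta\|v\|_{L^2(B_{r_3})}^{1-\theta}.
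$$

*(b) If $O$ is a bounded domain, $O_0\subset O$ is nonempty and open, and $O_1\Subset O$, then*
$$
\sup_{O_1}(|v|+|\nabla v|)\le C\|v\|_{L^2(O_0)}^\theta\|v\|_{L^2(O)}^{1-\theta}.
$$
*Here $\theta\in(0,1)$ depends only on the three sets. It does not depend on $q$, and it is unchanged by a common rotation or dilation of the sets.*

*Proof.* (a) Choose $r_1'<r_1$ and $r_2<r_3'<r_3$ with $\theta=\log(r_3'/r_2)/\log(r_3'/r_1')$. Take a cutoff $\chi$ supported in $\{r_1'<|y|<r_3\}$ and equal to $1$ near $\{r_1\le|y|\le r_3'\}$. Apply Lemma 1 to $\chi v$. For large $k$ the term $q\chi v$ is absorbed, and Caccioppoli's inequality gives
$$
\|v\|_{L^2(B_{r_2})}\le C(r_2/r_1')^\beta\|v\|_{L^2(B_{r_1})}+C(r_2/r_3')^\beta\|v\|_{L^2(B_{r_3})}.
$$
After enlarging $C$, this holds for all real $\beta\ge0$. Optimize in $\beta$.

(b) Apply (a) along finitely many chains of balls, then use interior $C^1$ estimates. ∎

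In particular, a solution that vanishes on a nonempty open subset of a domain vanishes identically.

## 3. A Carleman inequality for a chain of equations

In §§3–4, the constants $c,C>0$ depend only on $n$.

### 3.1 Harmonic polynomials

Let $\mathcal H_k$ be the space of complex harmonic polynomials in $y$ that are homogeneous of degree $k$, with $\mathcal H_k=0$ for $k<0$. Give it the inner product
$$
\langle H,H'\rangle=(2k+n-2)\int_{\mathbb S}H\overline{H'}
$$
and the associated norm $|\cdot|$. Define $K_j:\mathcal H_k\to\mathcal H_{k-1}$ and $P_j:\mathcal H_k\to\mathcal H_{k+1}$ by
$$
K_jH=\partial_{y_j}H,\qquad P_jH=(2k+n-2)y_jH-|y|^2\partial_{y_j}H.
$$
Homogeneity, the divergence theorem and the orthogonality of different degrees give
$$
\int_{\mathbb S}(K_jH')\overline H=(2k+n)\int_{\mathbb S}y_jH'\overline H\qquad(H\in\mathcal H_k,\ H'\in\mathcal H_{k+1}). \tag{2}
$$
Hence $P_j=K_j^*$. By (2) and Euler's identity, $\int_{\mathbb S}|\nabla H|^2=k(2k+n-2)\int_{\mathbb S}|H|^2$. Direct differentiation shows that, on $\mathcal H_k$,
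$$
K_lP_j-P_jK_l=(2k+n-2)\delta_{jl}+2(y_jK_l-y_lK_j). \tag{3}
$$
Consequently
$$
\sum_j|K_jH|^2=k(2k+n-4)|H|^2,\qquad \sum_j|P_jH|^2=(2k+n)(k+n-2)|H|^2. \tag{4}
$$

For $w=(w_1,\dots,w_n)\in\mathcal H_k^n$, define the Hermitian form
$$
\mathcal Q(w)=\sum_{j,l}\langle(K_lP_j-P_jK_l)w_l,w_j\rangle.
$$
By (2) and (3),
$$
\mathcal Q(w)=(2k+n-2)|w|^2+2\int_{\mathbb S}\Big|\sum_lK_lw_l\Big|^2-2\sum_{j,l}\int_{\mathbb S}K_jw_l\,\overline{K_lw_j}.
$$
The last sum has modulus at most $\sum_l\int_{\mathbb S}|\nabla w_l|^2=k|w|^2$. Therefore
$$
(n-2)|w|^2\le\mathcal Q(w)\le C(k+1)|w|^2. \tag{5}
$$

### 3.2 The inequality

For a function $a(x)$ with values in $\mathcal H_k$, the symbols $\partial_j,\nabla,\Delta$ refer to the variable $x$. Write
$$
P\cdot\nabla a=\sum_jP_j\partial_ja,\qquad |a|_*^2=|\nabla a|^2+(k+1)^2|a|^2.
$$

**Proposition 3.** *There are $\epsilon_0>0$ and $C_0\ge2$, depending only on $n$, with the following property. Let $0<r<1$, $\lambda\ge1$ and $\Lambda\ge C_0\lambda^2$. Put*
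$$
\mathcal A=\{r\le|x|\le1\},\qquad \psi=\tfrac12(|x|^2-r^2),\qquad W=\Lambda e^{\lambda\psi}.
$$
*For $k\ge0$, let $a_k\in H^2(\mathbb R^n;\mathcal H_k)$ be supported in $\mathcal A$, with $\|a_k\|_{H^1}=O(5^k)$. Put $a_{-1}=0$. If $F_k\ge0$ and*
$$
|\Delta a_k+2P\cdot\nabla a_{k-1}|\le\epsilon_0\big(|a_k|+|a_{k-1}|_*\big)+F_k\qquad(k\ge0),
$$
*then*
$$
\sum_{k\ge0}\int_{\mathcal A}W^{2k+2}|a_k|_*^2\le C\sum_{k\ge0}\int_{\mathcal A}W^{2k}F_k^2.
$$

The left side is not assumed finite. Its finiteness is an essential part of the conclusion.

*Proof.* **Step 1: regularized weights.** Fix an integer $k_0\ge1$. Choose nonincreasing sequences $(\lambda_k)_{k\ge0}$ and $(\Lambda_k)_{k\ge0}$ such that $(\lambda_k,\Lambda_k)$ equals $(\lambda,\Lambda)$ for $k\le k_0$ and equals $(0,\frac16)$ for all large $k$. With $\tau_k=\lambda_0+\dots+\lambda_{k-1}$ and $\tau_0=0$, we also require, for $k\ge1$,
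$$
\lambda_{k-1}-\lambda_k+\log\frac{\Lambda_{k-1}}{\Lambda_k}\le\frac1{C_0\lambda k},\qquad
\Lambda_k\ge C_0\lambda^{3/2}\Big(\frac{\tau_k}k\Big)^{1/2}. \tag{6}
$$
Such sequences exist because $\sum1/k=\infty$. First keep $\Lambda_k=\Lambda$ and lower $\lambda_k$ slowly to $0$. The second condition holds during this phase because $\tau_k\le\lambda k$. Afterwards $\tau_k$ is constant. Wait until the right side of the second condition is below $\frac16$, and then lower $\Lambda_k$ slowly to $\frac16$.

Put
$$
W_k=\Lambda_ke^{\lambda_k\psi},\qquad \omega_0=1,\qquad \omega_k=W_0\cdots W_{k-1}.
$$
On $\mathcal A$ we have $\omega_k\le W^k$, with equality for $k\le k_0$. For fixed $k_0$, also $\omega_k=O(6^{-k})$ there.

Let $(\cdot,\cdot)_k$ and $\|\cdot\|_k$ be the inner product and norm of $L^2(\omega_k^2dx)$. Since $\omega_k^2$ is a constant multiple of $e^{\tau_k|x|^2}$, the adjoint of $\partial_j$ in this space is $-D_j^{(k)}$, where
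$$
D_j^{(k)}=\partial_j+2\tau_kx_j,\qquad[\partial_j,D_l^{(k)}]=2\tau_k\delta_{jl}.
$$
The commutation relation gives, for compactly supported $v\in H^2$,
$$
\begin{aligned}
\|\nabla v\|_k^2&=\|D^{(k)}v\|_k^2+2n\tau_k\|v\|_k^2,\\
\|\Delta v\|_k^2&=\|D^{(k)}\!\cdot D^{(k)}v\|_k^2+4\tau_k\big(\|\nabla v\|_k^2+\|D^{(k)}v\|_k^2\big).
\end{aligned} \tag{7}
$$
All integrations by parts in this proof can be done for smooth functions and extended by density in $H^2$.

**Step 2: the first-order term.** Define
$$
Y_k=\|K\cdot D^{(k+1)}a_k\|_{k+1},\qquad E_k=\|P\cdot\nabla a_k\|_{k+1}^2-Y_k^2.
$$
In this step write $a=a_k$, $D=D^{(k+1)}$ and $\tau=\tau_{k+1}$. Note that $1\le\tau\le\lambda(k+1)$. We have
$$
\begin{aligned}
\|P\cdot\nabla a\|_{k+1}^2&=-\sum_{j,l}(K_lP_jD_l\partial_ja,a)_{k+1}\\
&=\sum_{j,l}(K_lP_jD_la,D_ja)_{k+1}+2\tau\sum_j\|P_ja\|_{k+1}^2.
\end{aligned}
$$
Also $Y_k^2=\sum_{j,l}(P_jK_lD_la,D_ja)_{k+1}$. Thus
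$$
E_k=\int\omega_{k+1}^2\mathcal Q(Da)+2\tau\sum_j\|P_ja\|_{k+1}^2. \tag{8}
$$
By (4), (5), (7) and $n\ge3$,
$$
E_k\ge c\Big(\|\nabla a_k\|_{k+1}^2+\tau_{k+1}(k+1)^2\|a_k\|_{k+1}^2\Big). \tag{9}
$$

We need a second lower bound. Put $w=\omega_{k+1}a$, so that $\nabla w=\omega_{k+1}Da-\tau xw$. The last term of (3) is antisymmetric in $j,l$, so it contributes nothing to $\int\mathcal Q(\nabla w)$. Since $\mathcal Q\ge0$,
$$
(2k+n-2)\int|\nabla w|^2=\int\mathcal Q(\nabla w)\le2E_k+C(k+1)\tau^2\|a\|_{k+1}^2.
$$
By (9) and $\tau\le\lambda(k+1)$, we have $(k+1)\tau^2\|a\|_{k+1}^2\le C\lambda E_k$. Hence
$$
Z_k^2:=\|\nabla a_k\|_{k+1}^2+\tau_{k+1}^2\|a_k\|_{k+1}^2\le\frac{C\lambda}{k+1}E_k,\qquad Y_k^2\le Ck^2Z_k^2\le C\lambda kE_k. \tag{10}
$$

**Step 3: the cross term.** For $k\ge1$, put
$$
I_k=\big(K\cdot D^{(k+1)}a_k,\ D^{(k-1)}\!\cdot D^{(k-1)}a_{k-1}\big)_k,\qquad R_k=(\Delta a_k,P\cdot\nabla a_{k-1})_k+I_k.
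$$
By (6), on $\mathcal A$,
$$
\omega_k^2=\frac{W_{k-1}}{W_k}\,\omega_{k+1}\omega_{k-1}\le e^{1/(C_0\lambda k)}\omega_{k+1}\omega_{k-1}.
$$
The Cauchy–Schwarz inequality, (7) and (10) therefore give
$$
\begin{aligned}
4|I_k|&\le\|\Delta a_{k-1}\|_{k-1}^2+4e^{2/(C_0\lambda k)}Y_k^2\\
&\le\|\Delta a_{k-1}\|_{k-1}^2+4Y_k^2+\frac C{C_0}E_k.
\end{aligned} \tag{11}
$$

To estimate $R_k$, put $\mu=\lambda_{k-1}$. The adjoint of $D_l^{(k-1)}$ for $(\cdot,\cdot)_k$ is $-(\partial_l+2\mu x_l)$. Hence $R_k=\sum_j(K_j\mathcal D_ja_k,a_{k-1})_k$, where
$$
\begin{aligned}
\mathcal D_j&=\sum_l(\partial_l+2\mu x_l)^2D_j^{(k+1)}-D_j^{(k)}\Delta\\
&=4\tau_{k+1}\partial_j+2\lambda_kx_j\Delta+\big(4\mu\,x\cdot\nabla+2n\mu+4\mu^2|x|^2\big)D_j^{(k+1)}.
\end{aligned}
$$
Integrate by parts once in the terms containing $\Delta$ and $x\cdot\nabla$. Since $\lambda_k\le\mu\le\tau_k$, $\tau_k\ge1$ and $\tau_{k+1}\le2\tau_k$, we obtain
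$$
|R_k|\le Ck\int\omega_k^2\Big[\tau_k|\nabla a_k||a_{k-1}|+\mu\big(|\nabla a_k|+\tau_k|a_k|\big)\big(|\nabla a_{k-1}|+\tau_k|a_{k-1}|\big)\Big].
$$
Now use $\omega_k\le\omega_{k+1}/\Lambda_k$, followed by (9) and (10):
$$
|R_k|\le\frac{Ck}{\Lambda_k}Z_k\big(\tau_k\|a_{k-1}\|_k+\mu Z_{k-1}\big)
\le\frac C{\Lambda_k}\Big(\sqrt{\lambda\tau_k/k}+\lambda\mu\Big)\sqrt{E_kE_{k-1}}.
$$
Monotonicity of $(\lambda_k)$ gives $\mu\le\tau_k/k\le\sqrt{\lambda\tau_k/k}$. So (6) implies
$$
|R_k|\le\frac C{C_0}(E_k+E_{k-1}). \tag{12}
$$

**Step 4: summation.** Put $g_k=\Delta a_k+2P\cdot\nabla a_{k-1}$. Expanding the square and using (11) and (12) gives, for $k\ge1$,
$$
\|g_k\|_k^2\ge\|\Delta a_k\|_k^2-\|\Delta a_{k-1}\|_{k-1}^2+4(Y_{k-1}^2-Y_k^2)+4E_{k-1}-\frac C{C_0}(E_k+E_{k-1}).
$$
Also $g_0=\Delta a_0$ and $Y_0=0$. The numbers $E_k$ and $Y_k$ decay geometrically, because $\omega_k=O(6^{-k})$, $\|a_k\|_{H^1}=O(5^k)$ and $\tau_k$ is eventually constant. The sum telescopes, and for $C_0$ large we get
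$$
3\sum_kE_k\le\sum_k\|g_k\|_k^2.
$$
Since $\omega_k\le6\omega_{k+1}$, the hypothesis and (9) give
$$
\|g_k\|_k^2\le C\epsilon_0^2(E_k+E_{k-1})+2\int_{\mathcal A}W^{2k}F_k^2,
$$
with $E_{-1}=0$. For $\epsilon_0$ small, the first term is absorbed. By (9),
$$
\sum_{k<k_0}\int_{\mathcal A}W^{2k+2}|a_k|_*^2\le C\sum_k\int_{\mathcal A}W^{2k}F_k^2.
$$
The constant does not depend on $k_0$. Let $k_0\to\infty$. ∎

## 4. Solutions vanishing at a moving point

Let $q\in L^\infty(\mathbb R^n)$ vanish outside $B_2$, with $\|q\|_\infty\le\epsilon$ and $\epsilon$ small in terms of $n$. Let $\Delta^{-1}$ denote the Newton potential. For a harmonic polynomial $h$, let $\mathsf Eh$ be the continuous solution of
$$
u=h+\Delta^{-1}(qu)
$$
given by the Neumann series. Then $(\Delta-q)\mathsf Eh=0$ and $|\mathsf E1|\ge\frac12$. Write $\mathcal H_{\le k}=\mathcal H_0\oplus\dots\oplus\mathcal H_k$.

**Lemma 4.** *For $x\in B_2$ and $k\ge0$ there are linear maps*
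$$
\mathcal H_k\ni H\mapsto h_{x,H}\in\mathcal H_{\le k},\qquad N_j(x):\mathcal H_k\to\mathcal H_{k-1}\quad(1\le j\le n),
$$
*respectively $C^{1,1}$ and Lipschitz in $x$, with the following properties.*

*(a) $h_{x,1}=1$, $\ \partial_{x_j}h_{x,H}=-h_{x,N_j(x)H}$, and $\sum_jN_jN_j=0$.*

*(b) On $\mathcal H_k$, $\ \|N_j-K_j\|\le C\epsilon$ and $\|\nabla N_j\|\le C\epsilon k$.*

*(c) $\|\mathsf Eh_{x,H}\|_{L^2(B(x,r))}\le Cr^k|H|$ for $0<r\le4$. If $k\ge1$, then $(\mathsf Eh_{x,H})(x)=0$.*

For $q=0$ these maps are $h_{x,H}(y)=H(y-x)$ and $N_j=K_j$.

*Proof.* In Steps 1–3 assume $q\in C_c^\infty(B_2)$. No constant will depend on derivatives of $q$.

**Step 1: an a priori bound.** Suppose $h\in\mathcal H_{\le k}$ has degree-$k$ part $H$, and suppose $u(z)=(\mathsf Eh)(x+z)$ is $O(|z|^k)$ at $0$. At infinity, $u-H=O(|z|^{k-1})$. This holds also for $k=0$, since $n\ge3$. Thus Lemma 1 applies to $u-H$ with $\beta=k-\frac12$.

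The function $F=\Delta u=q(x+\cdot)u$ is supported in $\overline{B_4}$. Therefore
$$
\|u-H\|_{(\beta)}\le64\epsilon\|1_{B_4}u\|_{(\beta)}.
$$
Since $\|1_{B_4}H\|_{(\beta)}=2\|H\|_{L^2(\mathbb S)}$, for small $\epsilon$ we obtain
$$
\|1_{B_4}u\|_{(\beta)}\le C\|H\|_{L^2(\mathbb S)}. \tag{13}
$$
In particular, $H=0$ implies $u=0$ on $B_4$, and hence $h=0$.

**Step 2: construction.** For $h\in\mathcal H_{\le k}$, let $\Theta_xh\in\mathcal H_{\le k-1}$ be the sum of the harmonic projections of the Taylor terms of $\mathsf Eh$ at $x$ of degrees less than $k$. The first nonzero Taylor term of a solution is harmonic. So $\Theta_xh=0$ exactly when $\mathsf Eh(y)=O(|y-x|^k)$.

By Step 1, $\Theta_x$ is injective on $\mathcal H_{\le k-1}$, hence bijective. Thus there is a unique
$$
h_{x,H}\in H+\mathcal H_{\le k-1}\quad\text{with}\quad \mathsf Eh_{x,H}(y)=O(|y-x|^k).
$$
It is linear in $H$ and smooth in $x$. Clearly $h_{x,1}=1$, and (13) gives (c).

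Let $k\ge1$. The polynomial $\partial_{x_j}h_{x,H}$ has degree at most $k-1$, and its image under $\mathsf E$ is $O(|y-x|^{k-1})$. By uniqueness, it equals $-h_{x,N_j(x)H}$, where $-N_j(x)H$ denotes its part of degree $k-1$.

**Step 3: estimates for $N_j$.** Put $u(z)=(\mathsf Eh_{x,H})(x+z)$. Since $\Delta u=O(|z|^k)$, the Taylor terms of degrees $k$ and $k+1$ are harmonic:
$$
u(z)=(A_k(x)H)(z)+(A_k^+(x)H)(z)+O(|z|^{k+2}), \tag{14}
$$
where $A_k:\mathcal H_k\to\mathcal H_k$ and $A_k^+:\mathcal H_k\to\mathcal H_{k+1}$.

For $\ell\in\{k,k+1\}$, let $u_\ell(s)$ and $F_\ell(s)$ be the projections of $u(s\,\cdot)$ and $F(s\,\cdot)$ onto spherical harmonics of degree $\ell$. The function $\phi=s^{-\ell}u_\ell$ is smooth on $[0,\infty)$ and satisfies $(s^{2\ell+n-1}\phi')'=s^{\ell+n-1}F_\ell$. Integrating twice gives
$$
\phi(\infty)-\phi(0)=\frac1{2\ell+n-2}\int_0^4s^{1-\ell}F_\ell(s)\,ds.
$$
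The left side is $H-A_kH$ for $\ell=k$, and $-A_k^+H$ for $\ell=k+1$. Since $2-\ell+\beta\in\{\frac32,\frac12\}$, the Cauchy–Schwarz inequality and (13) bound the $L^2(\mathbb S)$ norm of the integral by $C\epsilon\|H\|_{L^2(\mathbb S)}$. Hence
$$
\|A_k-I\|+\|A_k^+\|\le\frac{C\epsilon}{k+1}. \tag{15}
$$

Differentiate (14) in $x_j$ at fixed $z$. The derivative of the left side is $\partial_{z_j}u-(\mathsf Eh_{x,N_jH})(x+z)$. Comparing Taylor terms of degrees $k-1$ and $k$ yields
$$
N_j=A_{k-1}^{-1}K_jA_k,\qquad \partial_{x_j}A_k=K_jA_k^+-A_{k-1}^+N_j.
$$
For $k=0$, we have $N_j=0$ and the last term is absent.

The first formula and (15) give $\|N_j-K_j\|\le C\epsilon$. The second then gives $\|\nabla A_k\|\le C\epsilon$. Differentiating the first now gives $\|\nabla N_j\|\le C\epsilon k$. Finally, for $k\ge2$,
$$
\sum_jN_jN_j=A_{k-2}^{-1}\Big(\sum_jK_j^2\Big)A_k=0.
$$

**Step 4: bounded $q$.** Choose $q^\nu\in C_c^\infty(B_2)$ with $|q^\nu|\le\epsilon$ and $q^\nu\to q$ almost everywhere. Then $q^\nu\to q$ in $L^n$, so $\mathsf E^\nu h\to\mathsf Eh$ locally uniformly for every $h$.

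Fix $k$ and $H$. By (c) and the identity $h=\mathsf E^\nu h-\Delta^{-1}(q^\nu\mathsf E^\nu h)$, the polynomials $h^\nu_{x,H}$ are bounded uniformly in $x$ and $\nu$. By (a) and (b), they are uniformly $C^{1,1}$ in $x$, and the $N_j^\nu$ are uniformly Lipschitz. The Arzelà–Ascoli theorem and a diagonal argument give limits for all $k$. Properties (a)–(c) pass to these limits. ∎

## 5. Rigidity of a transfer map

**Proposition 5.** *There are $\rho\in(0,\frac1{20})$ and $\epsilon_1>0$, depending only on $n$, with the following property. Let $e\in\mathbb S$ and put*
$$
\mathcal O=\{\rho<|x|<\tfrac32\},\qquad \mathcal O_0=\{x\in\mathcal O:\ |x|>1\ \text{ or }\ x\cdot e<-\tfrac12|x|\}.
$$
*Let $q_1,q_2\in L^\infty(B_2)$ have norms at most $\epsilon_1$. Suppose that a bounded linear map*
$$
T:\{u\in L^2(B_2):\Delta u=q_1u\}\longrightarrow\{v\in L^2(\mathcal O):\Delta v=q_2v\}
$$
*satisfies $Tu=u$ on $\mathcal O_0$ for all $u$. Then $q_1=q_2$ on $\{\frac34<|x|<\frac32\}$.*

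*Proof.* **Step 1: the system.** Use §4 with $q=q_1$, and put $V=(T-I)\mathsf E$. Then
$$
(\Delta-q_2)Vh=(q_2-q_1)\mathsf Eh\quad\text{in }\mathcal O. \tag{16}
$$
For a linear map $Y$ from harmonic polynomials to functions on $\mathcal O$, define $Y_k^\sharp(x)\in\mathcal H_k$ by
$$
\langle Y_k^\sharp(x),\overline H\rangle=(Yh_{x,H})(x)\qquad(H\in\mathcal H_k).
$$
Expanding $h_{x,H}$ in a fixed basis writes the right side as a finite sum of fixed functions with $C^{1,1}$ coefficients. So the product rule applies, and Lemma 4(a) gives
$$
(\partial_jY)_k^\sharp=\partial_jY_k^\sharp+N_j^\top Y_{k-1}^\sharp. \tag{17}
$$
Here $\top$ is the transpose for the bilinear form $\langle\cdot,\overline{\,\cdot\,}\rangle$. In particular $K_j^\top=P_j$.

Put $a_k=V_k^\sharp$. These functions lie in $H^2_{\rm loc}(\mathcal O)$ and vanish for $|x|>1$. Apply (17) twice, and use (16) and $\sum_jN_jN_j=0$. This gives
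$$
\Delta a_k+2\sum_jN_j^\top\partial_ja_{k-1}+\sum_j(\partial_jN_j^\top)a_{k-1}=q_2a_k+f_k,\qquad f_k=(q_2-q_1)\mathsf E_k^\sharp. \tag{18}
$$
By Lemma 4(c), $f_k=0$ for $k\ge1$. The function $f_0$ is bounded.

We fix $\epsilon_1\le\epsilon_0$ so small that Lemma 4 applies and that, by Lemma 4(b),
$$
\Big|2\sum_j(N_j^\top-P_j)\partial_jb+\sum_j(\partial_jN_j^\top)b\Big|\le\epsilon_0|b|_*
$$
for all $k$ and all $\mathcal H_{k-1}$-valued functions $b$. From now on $C$ may depend on $T$ and $\rho$.

**Step 2: initial bounds.** Let $H\in\mathcal H_k$ with $|H|=1$, and put $u=\mathsf Eh_{x,H}$. For $|x|\le1$, Lemma 4(c) gives $\|u\|_{L^2(B_2)}\le C3^k$. Hence $\|Tu\|_{L^2(\mathcal O)}\le C3^k$. Interior $C^1$ estimates and (17) yield
$$
|a_k(x)|_*\le C(k+1)3^k\qquad(2\rho\le|x|\le1). \tag{19}
$$

If $2\rho\le|x|\le3\rho$, then also $\|u\|_{L^2(B_{4\rho})}\le C(7\rho)^k$. Apply Lemma 2(b) to $Tu$ on the shell $\{\rho<|y|<4\rho\}$, using $Tu=u$ on the part where $y\cdot e<-\frac12|y|$. The exponent $\theta$ depends only on $n$, by dilation invariance. We obtain
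$$
|a_k(x)|_*\le C(k+1)s^k\qquad(2\rho\le|x|\le3\rho),\qquad s=3(7\rho)^\theta. \tag{20}
$$
Put $\Lambda^{(0)}=3\cdot64^2C_0$. We fix $\rho$ so small that $3\Lambda^{(0)}s<1$.

**Step 3: one improvement.** Define
$$
\mathcal M(r,r';\Lambda)^2=\sum_{k\ge0}\Lambda^{2k+2}\int_{r<|x|<r'}|a_k|_*^2.
$$
Suppose that
$$
\lambda\ge1,\qquad0<\delta\le1/\lambda,\qquad2\rho\le r<r+\delta\le r'<1,\qquad\Lambda\ge3C_0\lambda^2.
$$
Take a cutoff $\chi$ that vanishes for $|x|\le r$, equals $1$ for $|x|\ge r+\delta$, and satisfies $|\nabla\chi|+|\Delta\chi|\le C\delta^{-2}$. By (18) and (19), the sequence $\chi a_k$ satisfies the hypotheses of Proposition 3 with
$$
F_k=|f_k|+C\delta^{-2}1_{\{r<|x|<r+\delta\}}\big(|a_k|_*+|a_{k-1}|_*\big).
$$
Use the weight $W=\frac13\Lambda e^{\lambda\psi}$. On $\{r<|x|<r+\delta\}$ we have $\lambda\psi\le1$, so $W\le\Lambda$ there. The term $f_0$ carries the weight $W^0=1$. Thus
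$$
\mathcal M\Big(r',1;\tfrac13\Lambda e^{\lambda(r'^2-r^2)/2}\Big)\le C\Big(1+\delta^{-2}\mathcal M(r,r+\delta;\Lambda)\Big), \tag{21}
$$
with $C$ independent of $r,r',\delta,\lambda,\Lambda$.

**Step 4: iteration.** First take $\lambda=1$, $r=2\rho$, $\delta=\rho$, $r'=\frac14$ and $\Lambda=3\Lambda^{(0)}$. The right side of (21) is finite by (20). Hence $\mathcal M(\frac14,1;\Lambda^{(0)})<\infty$.

For $\nu\ge0$, define
$$
r_\nu=\tfrac34-2^{-\nu-1},\qquad\Lambda^{(\nu+1)}=\tfrac13\Lambda^{(\nu)}\exp(2^{\nu+2}),\qquad\mathcal M_\nu=\mathcal M(r_\nu,1;\Lambda^{(\nu)}).
$$
Apply (21) with $r=r_\nu$, $r'=r_{\nu+1}$, $\lambda=1/\delta=64\cdot4^\nu$ and $\Lambda=\Lambda^{(\nu)}$. The condition $\Lambda\ge3C_0\lambda^2$ holds by induction, since $e^4/3>16$. Moreover $\lambda(r'^2-r^2)/2\ge2^{\nu+2}$. Therefore
$$
\mathcal M_{\nu+1}\le C16^\nu(1+\mathcal M_\nu).
$$
It follows that $\log(1+\mathcal M_\nu)=O(1+\nu^2)$, whereas $\log\Lambda^{(\nu)}\ge2^\nu$. Hence
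$$
\|a_0\|_{L^2(\{3/4<|x|<1\})}\le\mathcal M_\nu/\Lambda^{(\nu)}\longrightarrow0.
$$
So $V1=0$ for $\frac34<|x|<\frac32$. Now (16) and $|\mathsf E1|\ge\frac12$ give $q_1=q_2$ there. ∎

## 6. Proofs of Theorem B and Corollary C

Write $L_\alpha=\Delta-q_\alpha$ for $\alpha=1,2$. By density, $G_\alpha L_\alpha\varphi=\varphi$ for every compactly supported $\varphi\in H^2$. The transpose $G_\alpha^\top$ for the pairing $\int uv$ is again a Green operator for $L_\alpha$.

**Lemma 6.** *There is $r_0\in(0,\frac18)$, depending only on $n$, with the following property. Suppose that $B_5\subset O$ and that $G_1,G_2$ agree on $B_*=B(-e,1)$, where $e\in\mathbb S$. Then there is a bounded linear map*
$$
T_0:\{u\in L^2(B_1):L_1u=0\}\longrightarrow\{v\in L^2(B_{r_0}):L_2v=0\}
$$
*with $T_0u=u$ on $B_*\cap B_{r_0}$.*

*Proof.* Constants may depend on $G_\alpha$ and $q_\alpha$, but the exponents depend only on $n$. Normalize $\|u\|_{L^2(B_1)}=1$. Choose $\chi\in C_c^\infty(B_{3/4})$ equal to $1$ on $B_{2/3}$. Then $g=L_1(\chi u)$ is supported in $\{\frac23\le|y|\le\frac34\}$, satisfies $\|g\|_{L^2}\le C$, and $u=G_1g$ on $B_{1/2}$.

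Let $B'=B(-\frac34e,\frac18)\Subset B_*$. For $\varphi\in L^2(B_{1/2})$, the function $G_1^\top\varphi$ is annihilated by $L_1$ on $\{\frac12<|y|<1\}$. By Lemma 2(b), for every $t>0$,
$$
\Big|\int u\varphi\Big|=\Big|\int g\,G_1^\top\varphi\Big|
\le C\|G_1^\top\varphi\|_{L^2(B')}^\theta\|\varphi\|_{L^2}^{1-\theta}
\le C\big(t^{-\mu}\|G_1^\top\varphi\|_{L^2(B')}+t\|\varphi\|_{L^2}\big),
$$
where $\mu=(1-\theta)/\theta$. Take $t=2^{-\nu}$ and apply the Hahn–Banach theorem in $L^2(B')\oplus L^2(B_{1/2})$. This gives $g_\nu\in L^2(B')$ with
$$
\|g_\nu\|_{L^2}\le C2^{\mu\nu},\qquad\|u-G_1g_\nu\|_{L^2(B_{1/2})}\le C2^{-\nu}.
$$

The functions $v_\nu=G_2g_\nu$ satisfy $L_2v_\nu=0$ in $B_{1/2}$, and they equal $G_1g_\nu$ on $B_*$. Hence
$$
\|v_{\nu+1}-v_\nu\|_{L^2(B(-e/8,\,1/8))}\le C2^{-\nu},\qquad
\|v_{\nu+1}-v_\nu\|_{L^2(B(-e/8,\,1/4))}\le C2^{\mu\nu}.
$$
Choose $\theta'<1$ with $\theta'>\mu(1-\theta')$. Then choose $r_0$ so small that Lemma 2(a) holds with exponent $\theta'$ for the radii $\frac18$, $\frac18+r_0$, $\frac14$. The differences $v_{\nu+1}-v_\nu$ are then summable in $L^2(B_{r_0})$.

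The limit $T_0u=\lim v_\nu$ is annihilated by $L_2$, has norm at most $C$, and equals $u$ on $B_*\cap B_{r_0}$. By unique continuation these properties determine it, so $T_0$ is linear. ∎

### Proof of Theorem B

**Step 1: reduction to a touching ball.** Suppose $G_1,G_2$ agree on a ball $U_0$. For $\varphi\in C_c^\infty(U_0)$ we have $G_2L_1\varphi=\varphi$ on $U_0$. Applying $L_2$ shows that $q_1=q_2$ on $U_0$.

Let $U$ be the largest connected open subset of $O$ that contains $U_0$ and on which $q_1=q_2$. For $g\in L^2_c(U_0)$, unique continuation gives $(G_1-G_2)g=0$ on $U$. By transposition, for $g'\in L^2_c(U)$ the function $(G_1^\top-G_2^\top)g'$ vanishes on $U_0$, and hence on $U$. Thus $G_1,G_2$ agree on $U$.

Suppose $U\ne O$. Choose a point of $U$ close to a point of $\partial U\cap O$, and take the largest ball about it that lies in $U$. This ball has a boundary point $p\in O\setminus U$. We show that $q_1=q_2$ near $p$, which contradicts the maximality of $U$.

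Put $\sigma=\rho r_0/2$. This number depends only on $n$. Replace the ball by a small ball internally tangent to it at $p$, then translate and dilate. We may then assume
$$
p=0,\qquad B_5\subset O,\qquad B_*=B(-e,1)\subset U,\qquad81\sigma^{-2}\|q_\alpha\|_{L^\infty(B_4)}\le\epsilon_1.
$$

**Step 2: inversion.** Put
$$
o=-\sigma e,\qquad\iota(x)=o+\sigma x/|x|^2,\qquad u^*(x)=|x|^{2-n}u(\iota(x)).
$$
Then $\iota(e)=0$ and $\Delta u^*=\sigma^2|x|^{-4}(\Delta u)^*$. Define
$$
\tilde q_\alpha(x)=\sigma^2|x|^{-4}q_\alpha(\iota(x))\quad(\sigma/3<|x|<2),\qquad\tilde q_\alpha(x)=0\quad(|x|\le\sigma/3).
$$
Then $\|\tilde q_\alpha\|_\infty\le\epsilon_1$. The sets of Proposition 5 satisfy
$$
\iota(\mathcal O)\subset B_{r_0}\setminus\overline{B(o,2\sigma/3)},\qquad\iota(\mathcal O_0)\subset B_*. \tag{22}
$$
The first inclusion follows from $\sigma+\sigma/\rho<r_0$. For the second, $\iota$ maps $\{|x|>1\}$ into $B(o,\sigma)\subset B_*$. If instead $x\in\mathcal O$ and $x\cdot e<-\frac12|x|$, put $t=\sigma/|x|<r_0/2$. Then
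$$
|\iota(x)+e|^2\le(1-\sigma)^2-(1-\sigma)t+t^2<1.
$$

**Step 3: the transfer map.** Let $\tilde u\in L^2(B_2)$ solve $\Delta\tilde u=\tilde q_1\tilde u$. Define $u$ by $u^*=\tilde u$. Then $L_1u=0$ for $\sigma/2<|y-o|<3$.

Fix a smooth $\chi$ that vanishes near $\overline{B(o,\sigma/2)}$ and equals $1$ outside $B(o,2\sigma/3)$. On $B_1$, put $g=L_1(\chi u)$. It is supported in $\overline{B(o,2\sigma/3)}\subset B_*$. Define
$$
v=T_0(\chi u-G_1g)+G_2g\quad\text{on }B_{r_0}.
$$
Then $L_2v=g$, and $v=\chi u$ on $B_*\cap B_{r_0}$. By (22) and interior estimates, $T\tilde u=v^*|_{\mathcal O}$ satisfies the hypotheses of Proposition 5. Hence $\tilde q_1=\tilde q_2$ near $e$. That is, $q_1=q_2$ near $p$. ∎

### Proof of Corollary C

Push a small part of $\Gamma_0$ outwards by adding a bump function to its Lipschitz graph. This gives a Lipschitz domain $M'\supset M$ with $U=M'\setminus\overline M\ne\emptyset$ and $\overline{\partial M\cap M'}\subset\Gamma_0$. Extend both potentials to $U$ by the same constant $t>0$.

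For large $t$, both Dirichlet problems on $M'$ are uniquely solvable. Otherwise, for one of the potentials, there are null solutions $u_t\in H_0^1(M')$ with $\|u_t\|_{L^2}=1$ along a sequence $t\to\infty$. They satisfy $\|\nabla u_t\|_{L^2}^2+t\|u_t\|_{L^2(U)}^2\le C$. A subsequence converges weakly in $H^1$ and strongly in $L^2$ to a nonzero null solution in $H_0^1(M)$, contrary to the hypothesis.

Let $G_\alpha$ be the Dirichlet Green operators on $M'$, and let $g\in L^2_c(U)$. The trace of $G_1g$ on $\partial M$ is supported in $\Gamma_0$. Replace $G_1g$ inside $M$ by the solution for $q_2$ with the same trace. Test functions in $H_0^1(M')$ also have traces supported in $\Gamma_0$, so equality of the local data shows that the new function is $G_2g$. Thus $G_1,G_2$ agree on $U$, and Theorem B applies. ∎

## 7. Proof of Theorem A

### 7.1 The direct problem

Choose $R$ so that all obstacles, interfaces and inhomogeneities lie in $B_{R-3}$. In this section $\Omega$ stands for $\Omega\cap B_R$, which is connected.

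A *cell* is a component of $\Omega\setminus\Sigma$. A *box* is a set of the form
$$
Q=\{|x'-p'|<a,\ |x_n-\phi(x')|<a\}
$$
in orthonormal coordinates, with $\phi$ Lipschitz. The graph $S$ of $\phi$ splits it into two connected sides $Q^\pm$. Each point of $(\Sigma\cup\partial D)\setminus J$ has arbitrarily small boxes with $S=Q\cap(\Sigma\cup\partial D)$. One side lies in a cell, and the other lies in a different cell or in $D$.

We use the standard fact that a closed set of zero $(n-1)$-dimensional measure does not disconnect a domain.

The differential equation in (1) has the unique continuation property on every domain $O\subset\Omega$. Indeed, vanishing propagates within cells by Lemma 2. If $u$ vanishes on one side of an interface box, we may replace $\gamma$ there by its value on the other side. Then $\Delta u+\kappa^2mu=0$ in the whole box, so $u=0$ there. Finally, $O\setminus J$ is connected.

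Let $\mathcal N$ be the outgoing exterior Dirichlet-to-Neumann map on $\partial B_R$. On $X=\{u\in H^1(\Omega):u|_\Gamma=0\}$, consider the symmetric bilinear form
$$
\mathfrak a(u,\varphi)=\int_\Omega\gamma(\nabla u\cdot\nabla\varphi-\kappa^2mu\varphi)-i\int_{\partial D\setminus\Gamma}\eta u\varphi-\int_{\partial B_R}(\mathcal Nu)\varphi.
$$
By the standard properties of $\mathcal N$ [2, 13], $\mathfrak a(u,\bar u)$ satisfies Gårding's inequality, and $\operatorname{Im}\int_{\partial B_R}(\mathcal Nu)\bar u>0$ unless $u|_{\partial B_R}=0$.

If $\mathfrak a(u,\cdot)=0$, taking the imaginary part of $\mathfrak a(u,\bar u)$ shows that $u$ has zero Cauchy data on $\partial B_R$. Then $u=0$ by unique continuation. By the Fredholm alternative there is an isomorphism $\mathcal S:X^*\to X$ with $\mathfrak a(\mathcal SF,\cdot)=F$. In particular, (1) is well posed.

If $\gamma$ equals a constant $c$ on an open set $O\subset\Omega$, then $-c\mathcal S$ is a Green operator for $\Delta+\kappa^2m$ on $O$.

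### 7.2 From far fields to Green operators

Far-field patterns are analytic in each variable, so those of the two scatterers agree for all $\hat x$ and $d$. By Rellich's lemma, the scattered fields of plane waves agree outside $B_{R-3}$.

Let $U_0=\{R-1<|x|<R\}$ and $g\in L^2_c(U_0)$. The free outgoing field of $g$ solves the Helmholtz equation in $B_{R-1}$. By its spherical wave expansion, it is a limit in $H^1(B_{R-2})$ of finite linear combinations of plane waves. Its two scattered fields therefore agree on $U_0$. Hence $\mathcal S_1,\mathcal S_2$ agree on $U_0$.

Let $U$ be the largest connected open subset of $\Omega_1\cap\Omega_2$ that contains $U_0$ and on which $(m_1,\gamma_1)=(m_2,\gamma_2)$ almost everywhere. Unique continuation and symmetry, used as in Step 1 of the proof of Theorem B, show that
$$
\mathcal S_1\text{ and }\mathcal S_2\text{ agree on }U. \tag{23}
$$

### 7.3 Two lemmas at an interface

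Let $Q\Subset B_R$ be a box with $Q^+\subset U$, and suppose $\gamma_1=\gamma_2=c^+$ is constant on $Q^+$. We say that scatterer $\alpha$ has *type* $c_\alpha$ in $Q$ in the following cases:

* $c_\alpha\in(0,\infty)$, if $Q\subset\Omega_\alpha$ and $\gamma_\alpha=c_\alpha$ on $Q^-$;
* $c_\alpha=0$, if $Q^-\subset D_\alpha$ and $S\cap\Gamma_\alpha=\emptyset$;
* $c_\alpha=\infty$, if $Q^-\subset D_\alpha$ and $S\subset\Gamma_\alpha$.

If $Q^-\subset D_\alpha$, then one of the last two cases holds in some smaller box along $S$, because $\Gamma_\alpha$ is closed.

**Lemma 7.** *If both scatterers have a type in $Q$, then $c_1=c_2$.*

*Proof.* By Rademacher's theorem, we may place the origin at a point of $S$ where the graph is differentiable. There are complementary open half-spaces $\Pi^\pm$ such that each compact subset of $\Pi^\pm$ lies in $t^{-1}Q^\pm$ for all small $t>0$.

Fix a nonzero $g\in C_c^\infty(\Pi^+)$ with $g\ge0$. The sources $g_t=t^{-1-n/2}g(\cdot/t)$ are bounded in $L^{2n/(n+2)}$. So $u_{\alpha,t}=\mathcal S_\alpha g_t$ is bounded in $X_\alpha$. Extend it to $Q^-$ by zero if $c_\alpha=\infty$, and by a bounded $H^1$ extension operator if $c_\alpha=0$.

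On expanding balls, the functions $t^{n/2-1}u_{\alpha,t}(t\,\cdot)$ are bounded in $L^{2n/(n-2)}$, and their gradients are bounded in $L^2$. Along a subsequence they converge weakly in $H^1_{\rm loc}$ to functions $v_\alpha\in L^{2n/(n-2)}(\mathbb R^n)$ with $\nabla v_\alpha\in L^2$. By (23), $v_1=v_2$ on $\Pi^+$.

Test the equations with $t^{1-n/2}\varphi(\cdot/t)$, where $\varphi\in C_c^\infty(\mathbb R^n)$. These test functions have $L^2$ norm $O(t)$ and $L^2(S)$ norm $O(t^{1/2})$. So the zeroth-order and impedance terms disappear in the limit. For $c_\alpha<\infty$ we obtain
$$
c^+\int_{\Pi^+}\nabla v_\alpha\cdot\nabla\varphi+c_\alpha\int_{\Pi^-}\nabla v_\alpha\cdot\nabla\varphi=\int g\varphi.
$$
For $c_\alpha=\infty$ we take $\varphi$ supported in $\Pi^+$, and obtain $-c^+\Delta v_\alpha=g$ in $\Pi^+$ with $v_\alpha=0$ on $\Pi^-$.

In each case the energy identity shows that $v_\alpha|_{\Pi^+}$ is unique. The method of images gives
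$$
c^+v_\alpha(x)=w(x)+\frac{c^+-c_\alpha}{c^++c_\alpha}\,w(\check x)\qquad(x\in\Pi^+).
$$
Here $w=(-\Delta)^{-1}g>0$, the point $\check x$ is the reflection of $x$ in $\partial\Pi^+$, and the fraction means $-1$ if $c_\alpha=\infty$. The fraction is an injective function of $c_\alpha\in[0,\infty]$, so $c_1=c_2$. ∎

**Lemma 8.** *If both scatterers have the same type $c\in(0,\infty)$ in $Q$, then $Q\subset U$.*

*Proof.* We remove the interface by changing both media on the known side. Write $m=m_1=m_2$ on $Q^+$, and put
$$
\mathfrak b(u,\varphi)=\int_{Q^+}\Big[(c-c^+)(\nabla u\cdot\nabla\varphi-\kappa^2mu\varphi)-ic\,u\varphi\Big].
$$
The forms $\mathfrak a_\alpha+\mathfrak b$ satisfy Gårding's inequality. A null vector vanishes on $Q^+$, as one sees by taking imaginary parts. It is then a null vector of $\mathfrak a_\alpha$, hence zero. So these forms have bounded solution operators $\mathcal S_\alpha'$.

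Let $g\in L^2_c(Q^+)$ and $u_1=\mathcal S_1'g$. Then $u_1=\mathcal S_1F$ with $F=g-\mathfrak b(u_1,\cdot)$. This functional has the form
$$
F(\varphi)=\int_{Q^+}(f\varphi+\mathbf f\cdot\nabla\varphi),\qquad f,\mathbf f\in L^2(Q^+).
$$
Approximating $f$ and $\mathbf f$ shows that $F$ is a limit of functions in $C_c^\infty(Q^+)$, simultaneously in $X_1^*$ and $X_2^*$. By (23), $u_2=\mathcal S_2F$ equals $u_1$ on $U$. Thus $\mathfrak b(u_2,\cdot)=\mathfrak b(u_1,\cdot)$, which gives $u_2=\mathcal S_2'g$.

The operators $-c\mathcal S_\alpha'$ are therefore Green operators on $Q$ for $\Delta+\kappa^2m_\alpha+i1_{Q^+}$, and they agree on $Q^+$. Theorem B gives $m_1=m_2$ on $Q$. Hence $Q\subset U$. ∎

### 7.4 Conclusion

Put $J=J_1\cup J_2$.

**Step 1: a cell of either scatterer that meets $U$ is a cell of both and lies in $U$.**

Suppose a cell $C_1$ of the first scatterer meets $U$. Since $\Sigma_2$ has measure zero, $C_1\cap U$ meets a cell $C_2$ of the second scatterer. Let $O$ be a component of $C_1\cap C_2$ that meets $U$. Then $\gamma_1$ on $C_1$ and $\gamma_2$ on $C_2$ equal the same constant $c^+$. By (23) and Theorem B, $m_1=m_2$ on $O$. So $O\subset U$.

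Suppose there is a point $p\in(C_1\cap\partial O)\setminus J_2$. It cannot lie in $C_2$, so it lies in $\Sigma_2\cup\partial D_2$. Take a box $Q\subset C_1$ at $p$ for the second scatterer. One side $Q^+$ meets $O$, and hence lies in $O$. The first scatterer has type $c^+$ in $Q$. The second has a different type, possibly after passing to a smaller box. This contradicts Lemma 7.

Since $C_1\setminus J_2$ is connected, it follows that $C_1\setminus J_2\subset O$. So the open set $C_1$ misses $(\Sigma_2\cup\partial D_2)\setminus J_2$, and therefore misses its closure $\Sigma_2\cup\partial D_2$. Thus $C_1\subset C_2$ and $O=C_1$. By symmetry, $O=C_2$.

**Step 2: $\Omega_1\setminus J\subset U$.**

Since $\Omega_1\setminus J$ is connected, it suffices to show that each $p\in(\overline U\cap\Omega_1)\setminus J$ lies in $U$. Near $p$ the first scatterer has at most two cells. One of them, $C$, meets $U$ and has $p\in\overline C$. By Step 1, $C$ is a common cell contained in $U$. So we may assume $p\in\partial C$.

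Then $p\in\Sigma_1$ and $p\in\Sigma_2\cup\partial D_2$. Take a box at $p$ for the second scatterer, and inside it a box $Q$ for the first. In each box, $C$ occupies exactly one side. So $Q^+=Q\cap C$, and $Q^-=Q\setminus\overline C$ lies either in $D_2$ or in a single cell of the second scatterer.

The first scatterer has a type $c\in(0,\infty)$ in $Q$. Lemma 7 excludes $Q^-\subset D_2$ and shows that the second scatterer also has type $c$. Lemma 8 then gives $p\in U$.

**Step 3: the obstacle and the medium.**

By Step 2 and symmetry, $\Omega_1\setminus J=\Omega_2\setminus J\subset U$. Taking closures gives $D_1=D_2$. Since $U$ has full measure in $\Omega=\Omega_1=\Omega_2$, we have $m_1=m_2$ and $\gamma_1=\gamma_2$ almost everywhere.

**Step 4: the boundary condition.**

By (23) and density, $\mathcal S_1=\mathcal S_2$ on $L^2(\Omega)$. Since $L^2(\Omega)$ is dense in $X_\alpha^*$, the $H^1$ closure of $\mathcal S_\alpha L^2(\Omega)$ is $X_\alpha$. Hence $X_1=X_2$.

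If $p\in\Gamma_1\setminus\Gamma_2$, a bump function concentrated near $p$ lies in $X_2$. It does not lie in $X_1$, because $\Gamma_1$ is the closure of a relatively open set. By this and symmetry, $\Gamma_1=\Gamma_2=:\Gamma$.

Finally, $\mathcal S_1=\mathcal S_2$ on the common dual space, so $\mathfrak a_1=\mathfrak a_2$. Thus
$$
\int_{\partial D\setminus\Gamma}(\eta_1-\eta_2)u\varphi=0
$$
for all smooth $u,\varphi$ vanishing near $\Gamma$. This gives $\eta_1=\eta_2$ and completes the proof of Theorem A. ∎
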